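\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=\textnormal{(\arabic*)}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Dist}{Dist}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
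\newtheorem{example}[equation]{Example}

\begin{document}
\title[Representability of noetherian PI algebras]{The finite dual and the representability of noetherian PI algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every right noetherian PI ring containing a field embeds in a ring of matrices over a commutative ring, and we give an artinian example in which the commutative ring cannot be a field. This settles both forms of the representability problem for noetherian PI algebras. A field does suffice for algebras of finite Gelfand--Kirillov dimension over a perfect field. An arbitrary right noetherian PI ring embeds in the endomorphism ring of a finitely generated module over a commutative ring. The method comes from Reyes's treatment of the finite dual as a maximal spectrum that includes infinitesimal neighborhoods. We enlarge the finite dual to a module of distributions of finite order and show that this module is an injective cogenerator.
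\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Prologue: embedding rings in matrices}

A ring is \emph{representable} if it embeds in $\M_n(K)$ for a field $K$, and \emph{weakly representable} if it embeds in $\M_n(C)$ for a commutative ring $C$. Such a ring satisfies a polynomial identity, and it is an old problem to decide how far the converse holds. Finite generation as an algebra is not enough, by an example of Small~\cite{Sm71}. A chain condition alone is not enough either: Bergman showed that the finite ring $\End(\Z/p\oplus\Z/p^2)$ is not weakly representable~\cite{Be74}. Small's algebra is not noetherian and Bergman's ring contains no field, so the following question remains.
\begin{quote}
Is every right noetherian PI algebra over a field representable, or at least weakly representable?
\end{quote}

The semiprime case follows from Posner's theorem, so the difficulty lies in the nilradical. Anan'in proved that \emph{affine} right noetherian PI algebras are representable~\cite{An92}. Rowen and Small treated rings that are finite modules over a central noetherian subring containing a field~\cite{RS15}. Greenfeld and Rowen~\cite{GR20} obtained further cases, including that of a noetherian PI algebra which is finite over a commutative subalgebra isomorphic to its quotient by the nilradical. They record the general problem as open. We know of no earlier answer to either form of the question.

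The two forms turn out to have different answers. We prove the following.
\begin{enumerate}
\item Every right noetherian PI algebra over a field $k$ is weakly representable. If $k$ is perfect, the embedding can be chosen $k$-linear (Theorem~\ref{thm:main}).
\item Over every field there is a PI algebra, of length two on each side, that is not representable (Example~\ref{ex:counter}).
\item Over a perfect field, every right noetherian PI algebra of finite Gelfand--Kirillov dimension is representable. This and Anan'in's theorem are both cases of Theorem~\ref{thm:field}.
\item Every right noetherian PI ring embeds in $\End_C(M)$ for a finitely generated module $M$ over a commutative ring $C$ (Theorem~\ref{thm:rings}). Bergman's example shows that $M$ cannot always be free.
\end{enumerate}

\subsection{Thickening the points of the spectrum}

Our approach is taken from the work of Reyes~\cite{Re21}. Building on ideas of Takeuchi, Batchelor, Kontsevich--Soibelman and Le~Bruyn, he regards the finite dual $A^\circ$ of an algebra $A$ as a space of distributions on a noncommutative maximal spectrum. Its simple subcoalgebras are the points, and the rest of $A^\circ$ describes their infinitesimal neighborhoods. We use two features of his picture. First, at a point of the Azumaya locus the neighborhood is a commutative one tensored with a matrix coalgebra~\cite[\S4.1]{Re21}. Second, for noetherian $A$ these neighborhoods detect all finitely generated modules exactly when $A^\circ$ is an injective cogenerator. Using a theorem of Jategaonkar~\cite{Ja74}, Reyes shows that this is the case for affine noetherian PI algebras~\cite[\S3.2]{Re21}.

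A noetherian PI algebra $R$ that is not affine may have zero finite dual, as the field $k(x)$ does. We therefore pass to $\Lambda=R\otimes_k K$ for a field $K$ so large that every prime ideal of $R$ lies under a point of $\Lambda$. After this extension a point may have an infinite-dimensional tangent space, and $\Lambda^\circ$ can still be too small. So we admit every functional that vanishes on a finite product of points, whether or not that product has finite codimension. The central result, Theorem~\ref{thm:cogenerator}, is that these functionals form an injective cogenerator for right $R$-modules when $k$ is perfect. It follows that a single product of points meets $R$ trivially. The corresponding quotient of $\Lambda$ is a ring of matrices, because its infinitely many infinitesimal directions can be absorbed into a commutative ring of coefficients.

Jategaonkar's theorem is not available here, since $\Lambda$ need not be noetherian on either side. In its place we use an induction over the prime ideals of $R$. At each step the only computation takes place at an Azumaya point, where it is a computation in commutative algebra.

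\subsection{Outline of the paper}

Section~\ref{sec:dist} defines distributions of finite order and shows that the quotient of an algebra by a product of points is weakly representable. Section~\ref{sec:injective} proves an Artin--Rees theorem for products of points and deduces that the distributions form an injective cogenerator. Section~\ref{sec:rep} contains the embedding theorems and the counterexample. It closes with a discussion of imperfect base fields.

\section{Distributions on a noncommutative spectrum}\label{sec:dist}

We describe the points of a PI algebra in Subsection~\ref{sub:points} and their thickenings in Subsection~\ref{sub:order}. In Subsection~\ref{sub:matrices} we turn a thickened point into a ring of matrices.

Rings and their homomorphisms are unital, and a PI ring is one that satisfies a monic polynomial identity. Except in Subsection~\ref{sub:rings}, $k$ is a field, $K$ is an algebraically closed extension of $k$, $R$ is a nonzero $k$-algebra, and
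\[
\Lambda=R\otimes_k K.
\]
The ring $\Lambda$ is flat over $R$ on both sides. For a right ideal $I$ of $R$ we identify $I\otimes_k K$ with $I\Lambda$. If $\fb$ is an ideal of $\Lambda$, then
\begin{equation}\label{eq:tor1}
\Tor_1^R(R/I,\Lambda/\fb)\cong\Tor_1^\Lambda(\Lambda/I\Lambda,\Lambda/\fb)\cong(I\Lambda\cap\fb)/I\fb,
\end{equation}
naturally in $\fb$.

\subsection{Reminder on dual coalgebras and prime PI rings}\label{sub:points}

For an ideal $\fb$ of $\Lambda$, let $\fb^\perp\subseteq\Hom_K(\Lambda,K)$ consist of the functionals vanishing on $\fb$. It is a right $\Lambda$-module by the rule $(\phi\lambda)(\mu)=\phi(\lambda\mu)$, and $\fb$ annihilates it. The finite dual $\Lambda^\circ$ is the union of the $\fb^\perp$ over the ideals of finite codimension.

By a \emph{point} of $\Lambda$ we mean a maximal ideal $\m$ of finite codimension. Then $\Lambda/\m\cong\M_d(K)$ for some $d$, and the trace form gives an isomorphism of right modules
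\begin{equation}\label{eq:trace}
\Lambda/\m\cong\m^\perp.
\end{equation}
The spaces $\m^\perp$ are the simple subcoalgebras of $\Lambda^\circ$. Since $\Lambda$ is generated over $R$ by central elements, $P=\m\cap R$ is a prime ideal of $R$. We say that $\m$ \emph{lies over} $P$.

We need two facts about a prime PI ring $A$ with center $Z$; see \cite[13.6.4, 13.6.5]{MR01}. Every nonzero ideal of $A$ contains a nonzero element of $Z$. If $F$ is the fraction field of $Z$, then $Q=A\otimes_Z F$ is a finite-dimensional central simple $F$-algebra containing $A$.

When $R$ is PI and a prime ideal $P$ has been fixed, we use the letters $Z,F,Q$ in this sense for $A=R/P$. We write $F_P$ for $F$ if the prime must be named. We also put
\[
B=\Lambda/P\Lambda=A\otimes_k K,\qquad O=F\otimes_k K,\qquad B'=Q\otimes_k K=Q\otimes_F O.
\]
Thus $B'$ is the localization of $B$ at the central set $Z\setminus\{0\}$.

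\begin{lemma}\label{lem:points}
Let $P$ be a prime ideal of a PI algebra $R$, and let $\m$ be a point of $\Lambda$.
\begin{enumerate}
\item If $\m$ does not lie over $P$, then $\m B'=B'$.
\item If $\m$ lies over $P$, then $\Lambda/\m=B'/\m B'$, and $\m B'=\n B'$ where $\n$ is the kernel of a $K$-algebra homomorphism $O\to K$.
\end{enumerate}
If $F$ embeds in $K$ over $k$, then there is a point lying over $P$.
\end{lemma}

\begin{proof}
(1) If $P\not\subseteq\m$, then $\m+P\Lambda=\Lambda$ and so $\m B=B$. If $P\subsetneq\m\cap R$, then $(\m\cap R)/P$ contains a nonzero element of $Z$, which is a unit of $B'$.

(2) The nonzero elements of $Z$ map to nonzero scalars in $\Lambda/\m$. Hence $\Lambda/\m=B'/\m B'$, and $O$ maps onto the center $K$ of this algebra. Let $\n$ be the kernel. The algebra $B'/\n B'\cong Q\otimes_F K$ is simple and maps onto $B'/\m B'$, so $\n B'=\m B'$.

Finally, an embedding $F\to K$ over $k$ gives a homomorphism $\Lambda\to Q\otimes_F K$, which is surjective because $Q=AF$. Its kernel is a point, and it lies over $P$ because $A$ embeds in $Q\otimes_F K$.
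\end{proof}

We call $K$ \emph{large} for $R$ if every $F_P$ embeds in $K$ over $k$. This holds as soon as the transcendence degree of $K$ over $k$ is at least the cardinality of $R$.

\subsection{Distributions of finite order}\label{sub:order}

Let $\cG$ be the set of all finite products $\m_1\cdots\m_r$ of points of $\Lambda$. Repetitions are allowed, and the empty product is $\Lambda$. Since $\fa\fb\subseteq\fa\cap\fb$, the set $\cG$ is directed downward.

\begin{definition}
The module of \emph{distributions of finite order} on $R$ with values in $K$ is the right $\Lambda$-module
\[
\Dist_K(R)=\bigcup_{\fb\in\cG}\fb^\perp\subseteq\Hom_K(\Lambda,K).
\]
\end{definition}

A finite-dimensional left $\Lambda$-module is annihilated by a member of $\cG$, namely a product of the annihilators of its composition factors. In particular $\Lambda^\circ\subseteq\Dist_K(R)$. Equality holds exactly when all members of $\cG$ have finite codimension.

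The next lemma lets us move a product of points from one side of an ideal to the other. It requires finite generation on one side only.

\begin{lemma}\label{lem:move}
Let $I$ be an ideal of $R$ that is finitely generated as a right ideal. For every $\fa\in\cG$ there is $\fa'\in\cG$ with $\fa'I\Lambda\subseteq I\fa$.
\end{lemma}

\begin{proof}
Write $\fa=\m_1\cdots\m_r$. The bimodule $I\Lambda/I\m_i$ is finitely generated as a right module over $\Lambda/\m_i$, so it is finite-dimensional. Hence there is $\fc_i\in\cG$ with $\fc_iI\Lambda\subseteq I\m_i$. Applying these inclusions for $i=r,\dots,1$ in turn gives $\fc_1\cdots\fc_rI\Lambda\subseteq I\m_1\cdots\m_r$.
\end{proof}

\subsection{Thickened points as matrices}\label{sub:matrices}

We now show that $\Lambda/\fb$ is weakly representable for $\fb\in\cG$. Triangular embeddings of this kind go back to Lewin~\cite{Le74} and, for nilpotent algebras, to Bergman and Vovsi~\cite{Be83,BV83}. We include a proof of the version that we need. The first step realizes a system of compositions inside a commutative ring.

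\begin{lemma}\label{lem:intervals}
Let $U_1,\dots,U_r$ be $K$-vector spaces, and set $H_{ij}=\Hom_K(U_j,U_i)$ for $i<j$. There are a commutative $K$-algebra $C$ and injective linear maps $\iota_{ij}\colon H_{ij}\to C$ such that
\[
\iota_{ij}(f)\,\iota_{jl}(g)=\iota_{il}(f\circ g)\qquad(i<j<l).
\]
Moreover, $C$ has a nilpotent ideal of codimension one.
\end{lemma}

\begin{proof}
Consider the path with vertices $1,\dots,r$. A set $S$ of its edges is a disjoint union of maximal subpaths. Let $C_S$ be the tensor product over $K$ of one factor $H_{ij}$ for each maximal subpath, where $i<j$ are its endpoints. In particular $C_\varnothing=K$. Put $C=\bigoplus_S C_S$.

Declare the product of $C_S$ and $C_{S'}$ to be zero if $S$ and $S'$ have an edge in common. Otherwise each maximal subpath of $S\cup S'$ is a concatenation of maximal subpaths of $S$ and of $S'$. Given two pure tensors, compose their factors along each such concatenation, in the order in which they occur along the path. This defines a bilinear map $C_S\times C_{S'}\to C_{S\cup S'}$.

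The order of composition depends only on position along the path, so the product is commutative. A product of three pure tensors is zero in both bracketings unless the three sets of edges are pairwise disjoint. In that case both bracketings compose all the factors along each maximal subpath of the union, so the product is associative. Let $\iota_{ij}$ be the inclusion of the summand indexed by the subpath from $i$ to $j$. The ideal $\bigoplus_{S\neq\varnothing}C_S$ has codimension one, and its $r$th power is zero.
\end{proof}

\begin{proposition}\label{prop:matrices}
Let $\Lambda$ be any $K$-algebra, and let $\fb=\m_1\cdots\m_r$ be a product of $r\geq1$ points, with $\Lambda/\m_i\cong\M_{d_i}(K)$. Then $\Lambda/\fb$ embeds as a $K$-algebra in $\M_n(C)$, where $n=d_1+\dots+d_r$ and $C$ is a commutative $K$-algebra with a nilpotent ideal of codimension one.
\end{proposition}

\begin{proof}
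Filter the left module $N=\Lambda/\fb$ by $N_i=\m_{i+1}\cdots\m_r/\fb$, so that $N_0=0$, $N_r=N$ and $\m_iN_i=N_{i-1}$. Let $\rho_i\colon\Lambda\to\End_K(V_i)$ be the irreducible representation with kernel $\m_i$. Then $N_i/N_{i-1}\cong V_i\otimes_K U_i$ for a vector space $U_i$, possibly of infinite dimension.

Choose a $K$-linear splitting $N=\bigoplus_i V_i\otimes_K U_i$ of the filtration. An element $\lambda\in\Lambda$ acts by an upper triangular block matrix with diagonal blocks $\rho_i(\lambda)\otimes1$. Because the $V_i$ are finite-dimensional, its block in position $i<j$ is an element
\[
\lambda_{ij}\in\Hom_K(V_j,V_i)\otimes_K H_{ij}.
\]
With $C$ as in Lemma~\ref{lem:intervals}, let $\theta(\lambda)\in\End_K(\bigoplus_i V_i)\otimes_K C\cong\M_n(C)$ be the upper triangular block matrix with diagonal blocks $\rho_i(\lambda)\otimes1$ and remaining blocks $(\mathrm{id}\otimes\iota_{ij})(\lambda_{ij})$. For $i<l$ we have
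\[
(\lambda\mu)_{il}=\rho_i(\lambda)\mu_{il}+\sum_{i<j<l}\lambda_{ij}\mu_{jl}+\lambda_{il}\rho_l(\mu).
\]
Since the maps $\iota_{ij}$ respect composition, $\theta$ is an algebra homomorphism. It vanishes on $\fb$. Conversely, if $\theta(\lambda)=0$, then $\lambda$ acts as zero on $N$ by injectivity of the $\iota_{ij}$, and so $\lambda\in\fb$.
\end{proof}

\section{Distributions as an injective cogenerator}\label{sec:injective}

By Proposition~\ref{prop:matrices}, our task is to find $\fb\in\cG$ with $R\cap\fb=0$. We will obtain it from the injectivity of $\Dist_K(R)$, under the following hypothesis.
\begin{itemize}
\item[(\textbf{H})] $R$ is a right noetherian PI $k$-algebra, and for every prime ideal $P$ the field extension $F_P/k$ is separable or finitely generated.
\end{itemize}
Here \emph{separable} means that every finitely generated subextension has a separating transcendence basis. The condition on the fields $F_P$ is automatic if $k$ is perfect. It also holds if $R$ is affine. Indeed, choose an $F$-basis of $Q$ containing $1$, and let $F_0\subseteq F$ be generated over $k$ by the structure constants and the coordinates of finitely many generators of $A$. Then $A$ lies in the $F_0$-span of the basis, so $Z\subseteq F_0$ and $F=F_0$.

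An inverse system of abelian groups $(M_\fb)_{\fb\in\cG}$ is \emph{pro-zero} if for each $\fa\in\cG$ there is $\fb\subseteq\fa$ in $\cG$ such that $M_\fb\to M_\fa$ is zero. This property passes to subsystems and quotient systems. If $L\to M\to N$ is an exact sequence of systems with $L$ and $N$ pro-zero, then $M$ is pro-zero: choose $\fb$ with $L_\fb\to L_\fa$ zero, and then $\fc$ with $N_\fc\to N_\fb$ zero. We will express the Artin--Rees property by saying that a system of Tor groups is pro-zero, as is customary in commutative algebra; see~\cite{And74}.

\subsection{The neighborhood of an Azumaya point}

We begin with the commutative computation. In the separable case the bound does not depend on the number of variables, which allows $F$ to have infinite transcendence degree.

\begin{lemma}\label{lem:koszul}
Let $F/k$ be separable or finitely generated, let $O=F\otimes_k K$, and let $\n$ be the kernel of a $K$-algebra homomorphism $O\to K$. For every $n\geq0$ there is $m\geq n$ such that
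\[
\Tor_2^O(O/\n,O/\n^m)\to\Tor_2^O(O/\n,O/\n^n)
\]
is zero.
\end{lemma}

\begin{proof}
Suppose first that $F$ is finitely generated, so that $O$ is noetherian. Let $(L_\bullet,\partial)$ be a resolution of $O/\n$ by finitely generated free modules. The Artin--Rees lemma gives $m\geq n$ with $\partial L_2\cap\n^mL_1\subseteq\n^n\partial L_2$. If $x\in L_2$ is a cycle modulo $\n^m$, then $\partial x=\partial y$ for some $y\in\n^nL_2$. Thus $x-y$ is a boundary, and $x$ is a boundary modulo $\n^n$.

Now suppose that $F$ is separable. We show that $m=n+1$ works. Write $F$ as the directed union of its finitely generated subextensions $F_\alpha$, and set $O_\alpha=F_\alpha\otimes_k K$ and $\n_\alpha=\n\cap O_\alpha$. Then $O/\n^j=\varinjlim O_\alpha/\n_\alpha^j$ for every $j$. Tor commutes with simultaneous direct limits of rings and modules, so we may assume that $F$ is finitely generated as well as separable.

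In this case $O$ is a localization of a smooth $K$-algebra. Hence $O_\n$ is a regular local ring with coefficient field $K$. If $u=(u_1,\dots,u_s)$ is a regular system of parameters, then $O/\n^j\cong K[u]/(u)^j$ compatibly for all $j$. The group $\Tor_2^O(O/\n,O/\n^j)$ is the second homology of the Koszul complex of $K[u]$ reduced modulo $(u)^j$. The Koszul differential raises polynomial degree by one. So if $x$ is a $2$-cycle modulo $(u)^{n+1}$, its homogeneous components of degree less than $n$ are cycles over $K[u]$, and hence are boundaries. Its remaining component has degree $n$ and vanishes modulo $(u)^n$.
\end{proof}

A point lying over $P$ is an Azumaya point of $B=\Lambda/P\Lambda$. As in \cite[\S4.1]{Re21}, its neighborhood in $B$ is governed by the center.

\begin{lemma}\label{lem:azumaya}
Assume \textnormal{(\textbf{H})}. Let $\m$ be a point lying over $P$, and let $\n\subseteq O$ be as in Lemma~\ref{lem:points}. For each $\fa\in\cG$ there is $n\geq0$ such that
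\begin{equation}\label{eq:azumaya}
\Tor_i^B(\Lambda/\m,\,B/\m^e\fa B)\cong Q\otimes_F\Tor_i^O(O/\n,\,O/\n^{n+e})
\end{equation}
for all $i,e\geq0$, compatibly with the transition maps as $e$ varies. Consequently the system $\bigl(\Tor_2^B(\Lambda/\m,B/\fb B)\bigr)_{\fb\in\cG}$ is pro-zero.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:points} to each factor of $\fa$. This gives $\fa B'=\n^n\fc B'$, where $\fc$ is a product of maximal ideals of $O$ different from $\n$. Hence $\m^e\fa B'=\n^{n+e}\fc B'$. Since $B'$ is flat over $B$ and $\Lambda/\m=B'/\n B'$ is a $B'$-module, the left side of~\eqref{eq:azumaya} is
\[
\Tor_i^{B'}(B'/\n B',\,B'/\n^{n+e}\fc B')\cong Q\otimes_F\Tor_i^O(O/\n,\,O/\n^{n+e}\fc).
\]
The isomorphism comes from applying $Q\otimes_F-$ to a free $O$-resolution of $O/\n$. Now $O/\n^{n+e}\fc\cong O/\n^{n+e}\times O/\fc$, and $\Tor_i^O(O/\n,O/\fc)=0$ because $\n+\fc=O$. This proves~\eqref{eq:azumaya}. The last assertion follows from Lemma~\ref{lem:koszul} on taking $\fb=\m^e\fa$ with $e=m-n$.
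\end{proof}

\subsection{An Artin--Rees theorem}

We will twice use the following form of noetherian induction.

\begin{lemma}\label{lem:induction}
Let $R$ be a right noetherian PI ring. Let $\cC$ be a class of finitely generated right $R$-modules that contains $0$ and is closed under isomorphisms, extensions and direct summands. Suppose that the following holds for every prime ideal $P$: if $\cC$ contains all finitely generated modules whose annihilator strictly contains $P$, then $R/P\in\cC$. Then $\cC$ contains every finitely generated right $R$-module.
\end{lemma}

\begin{proof}
If not, choose a finitely generated $X\notin\cC$ whose annihilator $P$ is as large as possible. Suppose that $I_1I_2\subseteq P$ for ideals $I_1,I_2\supsetneq P$. Then $XI_1$ and $X/XI_1$ are finitely generated and have larger annihilators, so $X\in\cC$, a contradiction. Thus $P$ is prime, and $A=R/P$ belongs to $\cC$ by hypothesis.

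Since $Q$ is simple artinian, $X^s\otimes_A Q$ is a free $Q$-module of some rank $t\geq0$ for a suitable $s\geq1$. Clearing the central denominators of a basis gives a map $A^t\to X^s$ that becomes an isomorphism after inverting $Z\setminus\{0\}$. This map is injective because $A\subseteq Q$. Its cokernel is finitely generated and $Z$-torsion, so it is annihilated by one nonzero element of $Z$ and lies in $\cC$. Hence $X^s\in\cC$ and $X\in\cC$, again a contradiction.
\end{proof}

\begin{theorem}\label{thm:AR}
Assume \textnormal{(\textbf{H})}. For every finitely generated right $R$-module $X$, the system $\bigl(\Tor_1^R(X,\Lambda/\fb)\bigr)_{\fb\in\cG}$ is pro-zero. In particular, for every right ideal $I$ of $R$ and every $\fa\in\cG$ there is $\fb\in\cG$ with
\[
I\Lambda\cap\fb\subseteq I\fa.
\]
\end{theorem}

\begin{proof}
The second statement is the case $X=R/I$ of the first, by~\eqref{eq:tor1}. The modules satisfying the first statement form a class closed under extensions and direct summands. By Lemma~\ref{lem:induction} we may fix a prime $P$, assume the statement for modules whose annihilator strictly contains $P$, and prove it for $A=R/P$. Put
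\[
T_\fb=\Tor_1^R(A,\Lambda/\fb)=\Tor_1^\Lambda(B,\Lambda/\fb)=(P\Lambda\cap\fb)/P\fb.
\]
Left multiplication makes $(T_\fb)$ a system of left $B$-modules.

We claim that $(T_\fb/\m T_\fb)_{\fb\in\cG}$ is pro-zero for every point $\m$. There are three cases.

If $P\not\subseteq\m$, then $\m B=B$, and every $T_\fb/\m T_\fb$ is zero.

If $P\subsetneq\m\cap R$, choose a nonzero central element $c$ of $A$ in $(\m\cap R)/P$. The exact sequence $0\to A\xrightarrow{c}A\to A/cA\to0$ embeds $T_\fb/cT_\fb$ in $\Tor_1^R(A/cA,\Lambda/\fb)$, naturally in $\fb$. The latter system is pro-zero by the inductive assumption. The claim follows because $T_\fb/\m T_\fb$ is a quotient of $T_\fb/cT_\fb$.

Finally, suppose that $\m$ lies over $P$. We use the change of rings spectral sequence \cite[Theorem~5.6.6]{We94}
\[
E^2_{ij}=\Tor_i^B\bigl(\Lambda/\m,\Tor_j^\Lambda(B,\Lambda/\fb)\bigr)\Longrightarrow\Tor_{i+j}^\Lambda(\Lambda/\m,\Lambda/\fb).
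\]
Since $\Tor_1^\Lambda(\Lambda/\m,\Lambda/\fb)=(\m\cap\fb)/\m\fb$, its terms of low degree give an exact sequence
\begin{equation}\label{eq:five}
\Tor_2^B(\Lambda/\m,B/\fb B)\to\frac{T_\fb}{\m T_\fb}\to\frac{\m\cap\fb}{\m\fb}\to\Tor_1^B(\Lambda/\m,B/\fb B),
\end{equation}
natural in $\fb$. The first term is pro-zero by Lemma~\ref{lem:azumaya}. The third term is pro-zero because its transition map from the index $\m\fb$ to the index $\fb$ is zero. So the second term is pro-zero, and the claim is proved.

Now fix $\fa\in\cG$. Since $T_\fa\subseteq P\Lambda/P\fa$, Lemma~\ref{lem:move} provides points $\m_1,\dots,\m_r$ with $\m_1\cdots\m_rT_\fa=0$. Starting from $\fa_r=\fa$, use the claim to choose $\fa_{i-1}\subseteq\fa_i$ in $\cG$, for $i=r,\dots,1$, so that the image of $T_{\fa_{i-1}}$ in $T_{\fa_i}$ lies in $\m_iT_{\fa_i}$. The transition maps are left $B$-linear. Therefore the image of $T_{\fa_0}$ in $T_\fa$ lies in $\m_1\cdots\m_rT_\fa=0$.
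\end{proof}

\subsection{Injectivity}

We can now extend the cogenerator property of \cite[\S3.2]{Re21} to algebras that are not affine and are noetherian on one side only.

\begin{theorem}\label{thm:cogenerator}
Assume \textnormal{(\textbf{H})}, and let $D=\Dist_K(R)$.
\begin{enumerate}
\item $D$ is an injective right $R$-module.
\item If $K$ is large for $R$, then every finitely generated right $R$-module embeds in a finite direct sum of copies of $D$. In particular, $D$ is a cogenerator.
\item If $K$ is large for $R$, then $R\to\Lambda/\fb$ is injective for some $\fb\in\cG$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We verify Baer's criterion. Let $I$ be a right ideal of $R$ and let $f\colon I\to D$ be a homomorphism. Since $I$ is finitely generated, $f(I)\subseteq\fa^\perp$ for some $\fa\in\cG$. Extend $x\mapsto f(x)(1)$ to a $K$-linear functional $g$ on $I\otimes_k K=I\Lambda$. Then
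\[
g(x\lambda)=f(x)(\lambda)\qquad(x\in I,\ \lambda\in\Lambda),
\]
so $g$ vanishes on $I\fa$. By Theorem~\ref{thm:AR} it vanishes on $I\Lambda\cap\fb$ for some $\fb\in\cG$. Thus $g$ extends to a functional $\phi\in\fb^\perp$. For $x\in I$ we have $(\phi x)(\lambda)=g(x\lambda)=f(x)(\lambda)$. Hence $r\mapsto\phi r$ extends $f$ to $R$.

(2) Let $\cC$ be the class of finitely generated modules that embed in some $D^s$. It is closed under direct summands, and by~(1) it is closed under extensions. Every prime $P$ lies under a point $\m$ by Lemma~\ref{lem:points}, and then \eqref{eq:trace} gives $R/P\subseteq\Lambda/\m\cong\m^\perp\subseteq D$. Now apply Lemma~\ref{lem:induction}.

(3) Embed the right module $R$ in $D^s$, and let $(\phi_1,\dots,\phi_s)$ be the image of $1$. Choose $\fb\in\cG$ with all $\phi_i\in\fb^\perp$. An element of $R$ that maps into $\fb$ annihilates every $\phi_i$, so it is zero.
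\end{proof}

The conclusion of~(3) is left-right symmetric. Thus the embedding theorems below also hold for left noetherian rings.

\section{Representability of noetherian PI rings}\label{sec:rep}

We now apply Theorem~\ref{thm:cogenerator} to the question raised in the introduction. We consider commutative coefficients first, then coefficients in a field, and finally rings that contain no field.

\subsection{Matrices over a commutative ring}

\begin{theorem}\label{thm:main}
If $R$ satisfies \textnormal{(\textbf{H})}, then $R$ embeds as a $k$-algebra in $\M_n(C)$, where $C$ is a commutative local $k$-algebra with nilpotent maximal ideal. In particular, every right noetherian PI ring that contains a field is weakly representable.
\end{theorem}

\begin{proof}
Take $K$ large for $R$. By Theorem~\ref{thm:cogenerator}(3), $R$ embeds in $\Lambda/\fb$ for some $\fb\in\cG$. By Proposition~\ref{prop:matrices}, $\Lambda/\fb$ embeds in $\M_n(C)$ with $C$ as stated. A ring containing a field is an algebra over $\Q$ or $\Fp$. These fields are perfect, so (\textbf{H}) holds over them.
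\end{proof}

Part~(2) of Theorem~\ref{thm:cogenerator} gives the same conclusion for endomorphism rings, with no chain condition assumed on them.

\begin{corollary}
If $R$ satisfies \textnormal{(\textbf{H})} and $X\neq0$ is a finitely generated right $R$-module, then $E=\End_R(X)$ is weakly representable.
\end{corollary}

\begin{proof}
Take $K$ large for $R$. Then $X$ embeds in $(\fb^\perp)^s$ for some $\fb\in\cG$. This embedding factors through $N=X\otimes_R\Lambda/\fb$, so $X\to N$ is injective and $E$ acts faithfully on $N$. In the notation of the proof of Proposition~\ref{prop:matrices}, the left $E\otimes_kK$-module $N$ has a finite filtration whose factors are quotients of the modules $(X\otimes_RV_i)\otimes_KU_i$. Each $X\otimes_RV_i$ is finite-dimensional over $K$. So $N$ is annihilated by a product $\fc$ of points of $E\otimes_kK$, and $E\cap\fc=0$. Apply Proposition~\ref{prop:matrices} to $\fc$.
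\end{proof}

\subsection{Matrices over a field}

If the points of $\Lambda$ have finite-dimensional tangent spaces, then the finite dual needs no enlargement. This can be read from the modules of K\"ahler differentials $\Omega_{F_P/k}$.

\begin{theorem}\label{thm:field}
Assume \textnormal{(\textbf{H})}, and suppose that $\Omega_{F_P/k}$ is finite-dimensional over $F_P$ for every prime $P$. Then $\Dist_K(R)=\Lambda^\circ$. If $K$ is large for $R$, then $R$ embeds as a $k$-algebra in $\M_n(K)$ for some $n$.

The hypotheses hold for a right noetherian PI algebra $R$ in each of the following cases:
\begin{enumerate}
\item $R$ is affine;
\item $k$ is perfect and each $F_P$ has finite transcendence degree over $k$;
\item $k$ is perfect and $R$ has finite Gelfand--Kirillov dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that every member of $\cG$ has finite codimension, by induction on the number of factors. Suppose that $\fb\in\cG$ has finite codimension, and let $\m$ be a point, lying over $P$. Since $\m\cap\fb$ has finite codimension, it is enough to show that $(\m\cap\fb)/\m\fb$ is finite-dimensional.

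Consider its two neighbors in~\eqref{eq:five}. The space $T_\fb\subseteq P\Lambda/P\fb$ is finite-dimensional because $P$ is a finitely generated right ideal. By~\eqref{eq:azumaya}, the last term of~\eqref{eq:five} is either zero or isomorphic to $Q\otimes_F\n^j/\n^{j+1}$ for some $j\geq1$. It is finite-dimensional because $\n/\n^2\cong\Omega_{F/k}\otimes_FK$ is. This completes the induction, so $\Dist_K(R)=\Lambda^\circ$. When $K$ is large, Theorem~\ref{thm:cogenerator}(3) embeds $R$ in a finite-dimensional $K$-algebra, and hence in some $\M_n(K)$.

In case~(1) each $F_P$ is finitely generated over $k$, as noted after (\textbf{H}). In case~(2), $\Omega_{F/k}$ is the direct limit of the spaces $F\otimes_{F_\alpha}\Omega_{F_\alpha/k}$ over the finitely generated subextensions $F_\alpha$. These subextensions are separably generated, so the dimensions of the spaces are bounded by the transcendence degree of $F$. In case~(3), the center of $R/P$ contains a transcendence basis of $F_P$. The size of this basis is at most the Gelfand--Kirillov dimension of $R$, so case~(2) applies.
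\end{proof}

Case~(1) is Anan'in's theorem~\cite{An92}. Together with Theorem~\ref{thm:main}, it identifies the affine subalgebras of noetherian PI algebras.

\begin{corollary}
An affine algebra over a perfect field $k$ embeds in a right noetherian PI $k$-algebra if and only if it embeds in $\M_n(K)$ for some $n$ and some field $K\supseteq k$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, an affine subalgebra of a right noetherian PI algebra embeds in some $\M_n(C)$. Its image lies in $\M_n(C_0)$, where $C_0$ is generated by the entries of finitely many matrices. Theorem~\ref{thm:field}(1) applies to $\M_n(C_0)$. The converse holds because $\M_n(K)$ is noetherian and PI.
\end{proof}

Without a bound on the tangent spaces, a field of coefficients is not enough. The example is a first-order quantization of a symplectic space of infinite dimension.

\begin{example}\label{ex:counter}
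Let $k$ be any field, and let $F=k(x_1,y_1,x_2,y_2,\dots)$. For $a,a'\in F$ put
\[
\beta(a,a')=\sum_{i\geq1}\frac{\partial a}{\partial x_i}\,\frac{\partial a'}{\partial y_i},
\]
a finite sum. Give $R=F\oplus F\eps$ the product
\[
(a+b\eps)(a'+b'\eps)=aa'+\bigl(ab'+ba'+\beta(a,a')\bigr)\eps.
\]
This product is associative because $\beta$ is a derivation in each variable. The ideal $J=F\eps$ is central and has square zero, the quotient $R/J$ is the field $F$, and $J$ is one-dimensional over $F$. So $R$ is a local $k$-algebra of length two on each side. All commutators lie in $J$, so $R$ satisfies the identity $[[X_1,X_2],X_3]=0$.

We claim that \emph{there is no ring embedding of $R$ in $\M_n(C)$ with $C$ commutative and noetherian}. Suppose there were one. Let $Z_j$ be the centralizer in $\M_n(C)$ of $\{x_i\mid i\geq j\}$. These centralizers form an ascending chain of $C$-submodules. Since $[x_i,y_j]=\delta_{ij}\eps$, we have $y_j\in Z_{j+1}\setminus Z_j$ for all $j$. This is impossible in the noetherian $C$-module $\M_n(C)$.

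The only nonzero proper ideal of $R$ is $J$. It follows that the finite dual $\Lambda^\circ$ vanishes on $J$ for every choice of $K$, so the enlargement to $\Dist_K(R)$ is necessary. An embedding as in Theorem~\ref{thm:main} can be written down directly. Let $C$ be the commutative $F$-algebra with basis $1,\eta,s_i,t_i$ $(i\geq1)$, where $s_it_i=\eta$ and all other products of basis elements different from $1$ are zero. Then
\[
a+b\eps\longmapsto
\begin{pmatrix}
a&\sum_i\frac{\partial a}{\partial x_i}s_i&b\eta\\[3pt]
0&a&\sum_i\frac{\partial a}{\partial y_i}t_i\\[3pt]
0&0&a
\end{pmatrix}
\]
embeds $R$ in $\M_3(C)$.
\end{example}

\subsection{Rings that contain no field}\label{sub:rings}

The proof of Proposition~\ref{prop:matrices} splits a filtration linearly, which cannot be done over $\Z/p^2$. The next lemma avoids the splitting. The module that it produces need not be free.

\begin{lemma}\label{lem:end}
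Let $\Lambda$ be an algebra over a commutative ring $K$, and let $\m_1,\dots,\m_r$ be ideals such that each $\Lambda/\m_i$ is a finitely generated $K$-module. Then $\Lambda/\m_1\cdots\m_r$ embeds in $\End_C(M)$ for a commutative $K$-algebra $C$ and a finitely generated $C$-module $M$.
\end{lemma}

\begin{proof}
We may assume that $\m_1\cdots\m_r=0$. By descending induction on $i$, we construct a commutative $K$-algebra $C$ and left $\Lambda\otimes_KC$-modules $L\subseteq M$ with the following properties: $\Lambda$ acts faithfully on $M$, the $C$-module $M/L$ is finitely generated, and $\m_1\cdots\m_iL=0$. For $i=r$ take $C=K$ and $L=M=\Lambda$. For $i=0$ we will have $L=0$, which proves the lemma.

Suppose that $C,L,M$ are given for some $i\geq1$. In the direct product $\prod_{x\in L}L$, let $\tau$ be the element with coordinates $\tau_x=x$, and let $T=(\Lambda\otimes_KC)\tau$. Put $M'=M\oplus T$. For $x\in L$ define an endomorphism of this module by
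\[
t_x(y,\sigma)=(\sigma_x,0).
\]
Any product of two of these endomorphisms is zero. Hence they make $M'$ a module over $\Lambda\otimes_KC'$, where $C'=C[t_x\mid x\in L]$ is a polynomial ring. The submodule generated by $\tau$ is $L\oplus T$, since $t_x\tau=x$.

Put $L'=\m_i(L\oplus T)$. Then $\m_1\cdots\m_{i-1}L'=0$. The quotient $(L\oplus T)/L'$ is cyclic over $(\Lambda/\m_i)\otimes_KC'$, so it is finitely generated over $C'$. So is $M'/(L\oplus T)\cong M/L$. Thus $C',L',M'$ have the required properties for $i-1$.
\end{proof}

\begin{theorem}\label{thm:rings}
Every right noetherian PI ring embeds in $\End_C(M)$ for some commutative ring $C$ and some finitely generated $C$-module $M$.
\end{theorem}

\begin{proof}
The additive torsion of such a ring $R$ is a finitely generated right ideal, so it is annihilated by an integer $N\geq1$. It meets $NR$ trivially, and therefore $R$ embeds in $(R\otimes_\Z\Q)\times R/NR$. The conclusion passes to finite products, and Theorem~\ref{thm:main} covers $R\otimes_\Z\Q$. By the Chinese Remainder Theorem we may assume that $p^mR=0$ for a prime number $p$.

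Let $K_0$ be an algebraically closed field that is large for the $\Fp$-algebra $R/pR$. Let $K$ be its ring of Witt vectors, a discrete valuation ring of characteristic zero with $K/pK=K_0$. Set $\Lambda=R\otimes_\Z K$. Since $K$ is flat over $\Z$, the ring $\Lambda$ is flat over $R$ on both sides, and~\eqref{eq:tor1} holds. Define the points of $\Lambda$ to be the preimages of the points of $\Lambda/p\Lambda=(R/pR)\otimes_{\Fp}K_0$, and define $\cG$ as before. We check that the arguments of Section~\ref{sec:injective} apply.

A left $\Lambda$-module of finite length over $K$ has composition factors that are finite-dimensional over $K_0$, so it is annihilated by a member of $\cG$. Hence the proof of Lemma~\ref{lem:move} is valid with length in place of dimension.

Every prime $P$ of $R$ contains $p$, so $B=\Lambda/P\Lambda=(R/P)\otimes_{\Fp}K_0$. Lemmas~\ref{lem:points} and~\ref{lem:azumaya} concern only $B$ and the images of points in $B$. They remain available because $R/pR$ satisfies (\textbf{H}) over $\Fp$. The proof of Theorem~\ref{thm:AR} uses the coefficient ring only through these three lemmas and~\eqref{eq:tor1}, so that theorem holds for $\Lambda$.

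In Theorem~\ref{thm:cogenerator}, let the functionals take values in the injective $K$-module $K[1/p]/K$. Its injectivity allows $g$ to be extended to $\phi$ in the proof of~(1). Its $p$-torsion submodule is isomorphic to $K_0$, so $\m^\perp\cong\Hom_{K_0}(\Lambda/\m,K_0)$ and~\eqref{eq:trace} still holds. The proofs of~(2) and~(3) are then unchanged.

We conclude that $R$ embeds in $\Lambda/\fb$ for some $\fb\in\cG$, and Lemma~\ref{lem:end} completes the proof.
\end{proof}

\subsection{Further discussion}

For a right noetherian PI algebra over an imperfect field $k$, Theorem~\ref{thm:main} always gives an embedding of rings. We have shown that it can be made $k$-linear only under (\textbf{H}), and we do not know whether this is possible in general.

The condition on the fields $F_P$ cannot be dropped from Theorem~\ref{thm:cogenerator}. Let $k=\Fp(t)$, let $F$ be the perfect closure of $\Fp(s)$, and make $R=F[\eps]/(\eps^2)$ a $k$-algebra by $t\mapsto s+\eps$. Then $\Lambda$ has exactly one point $\m$, and for every $e\geq0$ we have
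\[
\eps\otimes1=\bigl(1\otimes t^{1/p^e}-s^{1/p^e}\otimes1\bigr)^{p^e}\in\m^{p^e}.
\]
So every distribution of finite order vanishes on $\eps$, although $R$ is commutative. A $k$-linear theorem for all imperfect fields would therefore need more than the nilpotent thickenings used here.

\end{document}
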